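\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}

\title[Ricci flow, Taub--NUT space, and collapse]{Ricci flow, Taub--NUT space, and finite-time collapse in generalized geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

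\begin{document}

\begin{abstract}
We show that Perelman's no local collapsing theorem fails for the Ricci flow on exact Courant algebroids over closed manifolds, in every dimension $n\geq 6$. On $S^2\times S^4$ we construct a smooth solution which collapses at a finite time $T$. Its curvature is of order $|\log (T-t)|/(T-t)$, and the product of Taub--NUT space with a plane is a singularity model. The construction starts from an explicit family of shrinking solitons on $S^4$, coming from Einstein--Weyl geometry, which degenerates to the Bismut-flat three-sphere. Fibring these solitons over a two-sphere produces a drift towards the degenerate end of the family, which we control by an exact conservation law for the linearized flow.
\end{abstract}

\maketitle

\section{Introduction}

The Ricci flow of a generalized metric on a Courant algebroid was defined by Garcia-Fernandez \cite{GF}, following work of Gualtieri in the exact case. On an exact Courant algebroid, with the Riemannian divergence, it is the system
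\begin{equation}\label{eq:GRF}
\partial_t g=-2\Ric+\tfrac12H^2,\qquad \partial_tH=-dd^*H
\end{equation}
for a metric $g$ and a closed three-form $H$, where $H^2_{ij}=H_{ikl}H_{jkl}$. This is the \emph{generalized Ricci flow}, known in physics as the one-loop renormalization group flow of the sigma model \cite{CFMP}. In this work we are concerned with its singularities.

When $H=0$, the study of singularities begins with Perelman's no local collapsing theorem \cite{Per}. A solution on $M^n\times[0,T)$, with $T<\infty$, is \emph{locally collapsing} at $T$ if there are times $t_k\to T$ and $g(t_k)$-balls $B_k$ of bounded radii $r_k$ such that
$$
|\Rm|\leq r_k^{-2}\ \text{ on }B_k,\qquad r_k^{-n}\Vol B_k\to0 .
$$
Perelman proved that this never happens for the Ricci flow on a closed manifold. As a result one can take smooth blow-up limits, and spaces such as the cigar soliton or Taub--NUT space are not among them.

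Much work has gone into extending this theory to \eqref{eq:GRF}. Perelman's energy has a monotone analogue \cite{OSW}, even on general Courant algebroids \cite{SSV}, but the derivative of his entropy acquires a term $-\frac16|H|^2$. Garcia-Fernandez and Streets \cite[Chapter 6]{GFS} proved noncollapsing for solutions which admit a \emph{torsion-bounding subsolution}, and singled out the search for a general monotone entropy as an important open problem. Such a subsolution is available for generalized K\"ahler structures of symplectic type \cite{ASU}, but Li and Ye \cite{LY} showed that it need not exist. Streets \cite{St} and Li \cite{Li} obtained monotonicity formulae weighted by an auxiliary dilaton, and these control only a weighted volume. Our main result is that the unconditional statement is false. A more precise version is given in Theorem \ref{th:main}.

\begin{theorem}\label{th:intro}
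For every $n\geq6$ there is a smooth solution of \eqref{eq:GRF} on a closed $n$-manifold, with $H$ exact, which is locally collapsing at a finite time. For $n=6$ the manifold is $S^2\times S^4$, and the product of Taub--NUT space with $\RR^2$ is a blow-up limit.
\end{theorem}

In particular, no functional of $(g,H,\tau)$ has all three properties from which Perelman deduces his theorem: monotonicity along the flow when $\partial_t\tau=-1$, a locally uniform lower bound in $\tau>0$ for each fixed $(g,H)$, and divergence to $-\infty$ along collapsing balls of radius $\sqrt\tau$. Our methods leave dimensions three, four and five open.

Let us describe the mechanism. A round three-sphere of radius $r$ is stationary for \eqref{eq:GRF} if it carries the right amount of $H$-flux. It is also the quotient of $S^4$ by a circle action with two fixed points. If the circles have length of order $\eps r$, with $\eps$ small, the fixed points can be modelled on Taub--NUT space. On $S^4$ the flux is no longer protected by topology, and it leaks out slowly through these two points. This is related to the unwinding of strings by Kaluza--Klein monopoles, studied in connection with T-duality in \cite{GHM}. The sphere and the circles turn out to shrink at exactly the same rate, so that there is a shrinking soliton on $S^4$ for each $\eps$. We then use the circle action to fibre $S^4$ over a shrinking two-sphere. The curvature of this bundle makes the circles shrink slightly faster, and $\eps$ tends to zero like $|\log(T-t)|^{-1/3}$.

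The metrics on $S^4$ are not new. They are the Einstein--Weyl structures of Madsen, Pedersen, Poon and Swann \cite{MPPS} and Bonneau \cite{Bon}, which Ferreira \cite{Fer} interpreted as Einstein metrics with skew torsion. We have not found in the literature the observation that they are self-similar solutions of \eqref{eq:GRF}.

The main difficulty is to follow the flow along a family which degenerates. The drift is very small, and it competes with a second slow mode, the infinitesimal form of Sfetsos' $\lambda$-deformation of the three-sphere \cite{Sf}. We deal with both problems using an integral identity special to dimension four (Lemma \ref{lem:identity}). It gives an exact conservation law for the linearized flow, and it shows that the second mode is stable (Proposition \ref{prop:slow}). The remainder of the proof uses modulation and energy estimates, as in the blow-up theory of dispersive equations \cite{MR}, and a shooting argument, as in \cite{AIK}. Ricci-flat bubbles were glued into solutions of the Ricci flow by Brendle and Kapouleas \cite{BK}.

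\section{The flow with symmetries}

\subsection{Invariant pairs on the four-sphere}\label{subsec:invariant}

Let $U(2)$ act on $S^4\subset\mathbb C^2\times\RR$, and let $K$ be the generator of its centre with period $4\pi$. Away from the poles, $S^4$ is the product of an interval with $S^3$. Let $\gamma$ be the unit round metric on $S^2$, let $\omega$ be its area form, and let $\theta$ be the Hopf connection, with $\theta(K)=1$ and $d\theta=\omega$.

We also use two involutions: complex conjugation, and the reflection exchanging the poles. A function, vector field or symmetric tensor is called \emph{invariant} if it is preserved by $U(2)$ and by both involutions. A two-form or three-form is called invariant if it is preserved by $U(2)$ and reversed by both involutions. With a suitable orientation, an invariant pair is of the form
$$
g=ds^2+c^2\theta^2+a^2\gamma,\qquad H=\lambda a^2c\,ds\wedge\omega=\lambda\,\iota_KdV ,
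$$
with $\lambda$ smooth. Put $e=c\theta$. An invariant two-tensor is a sum $u=h+\beta$, where
$$
h=h_0\,ds^2+h_1\,e^2+h_2\,a^2\gamma,\qquad \beta=\beta_1\,ds\wedge e+\beta_2\,a^2\omega .
$$
We call $h_i,\beta_i$ its \emph{components}. Under the reflection, $\beta_2$ is odd and the others are even. Let $X$ be the squared norm on $\mathbb C^2$. Near a pole, the smooth invariant two-tensors are the combinations of
\begin{equation}\label{eq:smooth}
X^{-1}dX^2+X(\theta^2+\gamma),\quad dX^2,\quad (X\theta)^2,\quad d(X\theta),\quad dX\wedge X\theta
\end{equation}
with coefficients smooth in $X$.

The tensor $E=\Ric-\frac14H^2$ has components
\begin{equation}\label{eq:E}
\begin{gathered}
E_0=-\frac{2a_{ss}}a-\frac{c_{ss}}c-\frac{\lambda^2c^2}2,\qquad
E_1=-\Delta\log c+\frac{c^2}{2a^4},\\
E_2=-\Delta\log a+\frac1{a^2}-\frac{c^2}{2a^4}-\frac{\lambda^2c^2}2 .
\end{gathered}
\end{equation}

Suppose that $\lambda>0$, and let $\zeta$ be an invariant function. For an invariant variation $(\dot g,\dot H)$, with $\dot H=\mu\,\iota_KdV$, define
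$$
I_\zeta(\dot g,\dot H)=\int\Big(\big\la\dot g-\tfrac12(\tr\dot g)g,\nabla(\lambda^{-1}d\zeta)\big\ra+\zeta\big(c^2\mu-\lambda\dot g(K,K)\big)\Big)dV .
$$

\begin{lemma}\label{lem:identity}
We have $I_\zeta(g,H)=0$ and $I_\zeta(-2E,-dd^*H)=0$.
\end{lemma}

\begin{proof}
In the first case the integrand is a divergence. For the second, note that $\frac14H^2=\frac12\lambda^2(c^2g-K^\flat\otimes K^\flat)$ and $\nabla_KK=-\frac12\nabla c^2$. The contracted Bianchi identity therefore gives
$$
\dv E-\tfrac12d\tr E=\tfrac12c^2\lambda\,d\lambda ,
$$
so the first term of $I_\zeta$ integrates to $\int c^2\la d\lambda,d\zeta\ra dV$. Since $*H=\pm\lambda K^\flat$, the function $\mu$ for $\dot H=-dd^*H$ satisfies $\mu K^\flat=-d^*d(\lambda K^\flat)$. Using the Killing equation,
\begin{equation}\label{eq:mu}
\begin{split}
c^2\mu&=K^j\nabla^i\big(K_j\nabla_i\lambda-K_i\nabla_j\lambda+2\lambda\nabla_iK_j\big)\\
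&=\dv(c^2\nabla\lambda)-2\lambda E(K,K).
\end{split}
\end{equation}
The second term of $I_\zeta$ thus integrates to $\int\zeta\dv(c^2\nabla\lambda)dV$, which cancels the first.
\end{proof}

\subsection{Reduction from dimension six}

Let $M=S^3\times_{U(1)}S^4$ be the bundle over $S^2$ associated with the Hopf fibration by the action of $K$. It is the sphere bundle of $\mathcal O(1)^{\oplus2}\oplus\RR$. This real vector bundle has $w_2=0$, so it is trivial and $M\cong S^2\times S^4$. Write $\gamma',\omega',\theta'$ for the data on the base. Then $\bar\theta=\theta+\theta'$ is defined on $M$ away from the two polar sections, and $d\bar\theta=\omega+\omega'$.

Take an invariant pair $(g,H)$, an invariant function $z>0$, and a smooth one-form $\eta=p_1ds$ on $S^4$ with $p_1$ even. They define a smooth metric and a smooth closed three-form on $M$:
\begin{equation}\label{eq:ansatz}
\bar g=ds^2+c^2\bar\theta^2+a^2\gamma+z\gamma',\qquad \bar H=H+\eta\wedge\omega' .
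\end{equation}

\begin{proposition}\label{prop:reduction}
Suppose that on $S^4$ we have
\begin{equation}\label{eq:reduced}
\begin{split}
\partial_tg&=-2E+z^{-2}\big(dz^2+\eta^2-K^\flat\otimes K^\flat\big),\\
\partial_tH&=d\big(-d^*H+z^{-2}\eta\wedge K^\flat\big),\\
\partial_tz&=\Delta z-2+z^{-1}\big(c^2+|\eta|^2-|dz|^2\big),\\
\partial_t\eta&=d\big(\dv\eta-2z^{-1}\la dz,\eta\ra\big)-\lambda c^3a^{-2}ds-c^2z^{-2}\eta .
\end{split}
\end{equation}
Then \eqref{eq:ansatz} solves \eqref{eq:GRF}, after pull-back by a family of diffeomorphisms.
\end{proposition}

The form $\lambda c^3a^{-2}ds$ is the contraction of $H$ with $dK^\flat$, so the system is smooth across the poles.

\begin{proof}
The tensor $\bar E$ of $(\bar g,\bar H)$ is diagonal by symmetry. Along $S^4$ it equals
$$
E-\nabla^2\log z-\tfrac12z^{-2}\big(dz^2+\eta^2-K^\flat\otimes K^\flat\big),
$$
and its eigenvalue along the base is
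$$
-\tfrac12\Delta\log z-\tfrac12|d\log z|^2+z^{-1}-\tfrac12z^{-2}(c^2+|\eta|^2).
$$
Since $d(ds\wedge\bar\theta)=-ds\wedge(\omega+\omega')$, integration by parts against the density $a^2cz\,ds$ gives
\begin{equation}\label{eq:dstar}
-d^*\bar H=\frac{a^2}{cz}(\lambda c^2z)_s\,\omega+\frac z{a^2c}\Big(\frac{a^2cp_1}z\Big)_s\omega'+\Big(\frac{\lambda c^3}{a^2}+\frac{c^2p_1}{z^2}\Big)ds\wedge\bar\theta .
\end{equation}
Hence \eqref{eq:GRF} is the system \eqref{eq:reduced} with the Lie derivative of each unknown along $\nabla\log z$ added on the right.
\end{proof}

We will regard \eqref{eq:reduced} as the generalized Ricci flow on $S^4$ with a forcing term. The auxiliary fields are controlled by the next inequality.

\begin{lemma}\label{lem:p}
Let $p=p_1+iz_s$, so that $|p|^2=|\eta|^2+|dz|^2$, and put $D=2(a_s/a)^2+(c_s/c)^2+\frac12\lambda^2c^2$. Along \eqref{eq:reduced}, away from the poles,
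$$
(\partial_t-\Delta)|p|^2\leq-2D|p|^2+\frac{4|p|^4}{z^2}+2|p|\Big(\frac{|\lambda|c^3}{a^2}+\frac{2c|c_s|}z\Big).
$$
\end{lemma}

\begin{proof}
We have $\partial_t\log ds=-E_0+|p|^2/2z^2$ and $E_0+(\log a^2c)_{ss}=-D$. The last two equations in \eqref{eq:reduced} therefore combine into
$$
\partial_tp=\Delta p-\Big(D+\frac{|p|^2}{2z^2}+\frac{c^2}{z^2}\Big)p+i\Big(\frac{p^2}z\Big)_s-\frac{\lambda c^3}{a^2}+\frac{2icc_s}z .
$$
Multiply by $2\bar p$, take real parts, and use $4|p|^2|p_s|/z\leq2|p_s|^2+2|p|^4/z^2$.
\end{proof}

\section{A collapsing family of shrinking solitons}

\subsection{Explicit solutions}

For $0<\eps<\pi$, put $L=\pi-\eps$ and $\kappa=\sin\eps$. Let $x_5$ be the height function on $S^4$, and set $x=L(1-x_5)/2$ and $\bar x=L-x$. With $J(x)=\int_0^x\sin^2$, define
$$
y=\sin x\sin\bar x,\qquad
U=\frac1{J(L)}\Big(\frac{\sin\bar x}{\sin x}J(x)+\frac{\sin x}{\sin\bar x}J(\bar x)\Big),\qquad
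\Lambda=\frac\kappa{J(L)} .
$$

\begin{proposition}\label{prop:soliton}
The pair
$$
g_\eps=U^{-1}dx^2+\kappa^2U\theta^2+y\gamma,\qquad H_\eps=2y\,dx\wedge\omega
$$
is smooth on $S^4$ and has $\lambda=2/\kappa$. It satisfies $E=\Lambda g_\eps$ and $dd^*H_\eps=2\Lambda H_\eps$. Consequently $(1-2\Lambda t)(g_\eps,H_\eps)$ solves \eqref{eq:GRF}.
\end{proposition}

\begin{proof}
The functions $U=x/\kappa+O(x^2)$ and $y=\kappa x+O(x^2)$ are smooth at $x=0$, so the pair is smooth by \eqref{eq:smooth}. Primes will denote derivatives in $x$. We use the identities
\begin{gather*}
y''=-2\cos L-4y,\qquad y'^2=\kappa^2-4y\cos L-4y^2,\\
\kappa y'=\sin^2\bar x-\sin^2x,\qquad \kappa^2-2y\cos L=\sin^2x+\sin^2\bar x,
\end{gather*}
and $J(x)+J(\bar x)=J(L)-\kappa y$. The logarithmic derivative of $\sin x/\sin\bar x$ is $\kappa/y$, so
$$
yU'=\Lambda\Big(\frac{\sin x}{\sin\bar x}J(\bar x)-\frac{\sin\bar x}{\sin x}J(x)\Big).
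$$
Substitution gives
\begin{equation}\label{eq:ODE}
(yU')'=\frac{\kappa^2U}y-2\Lambda y,\qquad (Uy')'=2-\frac{\kappa^2U}y-4Uy-2\Lambda y,
\end{equation}
and $2yy''=y'^2-\kappa^2-4y^2$. Since $\Delta f=(yUf')'/y$, these three equations say that $E_1=\Lambda$, $E_2=\Lambda$ and $E_0=E_1$ in \eqref{eq:E}. The equation for $H_\eps$ follows from \eqref{eq:mu}.
\end{proof}

By \eqref{eq:dstar}, the coclosed primitive of $H_\eps$ is
\begin{equation}\label{eq:b}
b=\frac{d^*H_\eps}{2\Lambda}=-\frac1\Lambda\Big(yU'\omega+\frac{\kappa^2U}y\,dx\wedge\theta\Big).
\end{equation}
The tensor $Z=g_\eps+b$ generates the rescaling of the pair.

\subsection{The degenerate limit}

From now on $\eps$ is small, so that $\Lambda=2\eps/\pi+O(\eps^3)$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are independent of $\eps$, and $o(\cdot)$ refers to $\eps\to0$. Unless stated otherwise, norms and derivatives are those of $g_\eps$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ product and norm, using the volume measure normalized to have mass one. Put
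$$
\rho=\eps+\min(x,\bar x),\qquad \|u\|_1^2=\|\nabla u\|^2+\|u/\rho\|^2,\qquad [u]=\sup\big(|u|+\rho|\nabla u|\big).
$$
By symmetry, we work on the half $x\leq L/2$. The derivative $\partial_\eps$ is taken at a fixed point of $S^4$.

\begin{definition}
A family of invariant functions or two-tensors, smooth at the poles, is \emph{regular} if its components are smooth functions of $(x,\eps,\eps/\rho)$ on $[0,\frac\pi2]\times[0,\frac12]\times[0,1]$.
\end{definition}

The function $\rho U/x$ is smooth in $(x,\eps)$ and equals $1$ at $\eps=0$. Hence
\begin{equation}\label{eq:Uy}
U=\frac x\rho(1+\eps f_1),\qquad y=x\rho(1+\rho^2f_2),\qquad f_1,f_2\text{ regular}.
\end{equation}
There are two limits. In the coordinate $X=x/\eps$, the metrics $\eps^{-2}g_\eps$ extend smoothly to $\eps=0$, where they become the Taub--NUT metric on $\RR^4$,
$$
g_{TN}=V(dX^2+X^2\gamma)+V^{-1}\theta^2,\qquad V=1+X^{-1}.
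$$
In this limit $b$ tends to $-\frac\pi2\omega_0$, where $\omega_0=d(\theta/V)$. On compact subsets of $0<x<\pi$, after unwrapping the orbits of $K$ locally, $(g_\eps,H_\eps)$ converges to $S^3\times\RR$ with $H=2dV_{S^3}$.

\begin{lemma}\label{lem:geometry}
The following hold uniformly in $\eps$.
\begin{enumerate}[i)]
\item The region $\rho_0/2\leq\rho\leq2\rho_0$ has measure $\asymp\rho_0^3$ for each value $\rho_0$ of $\rho$. When it is rescaled by $\rho_0^{-2}$, and locally unwrapped if $\rho_0\geq4\eps$, the metric and the three-form have bounded geometry to all orders.
\item If $A$ is regular, then so is $\eps\partial_\eps A$, and $\rho^j|\nabla^jA|\lesssim1$ for all $j$. The components of $A$ differ from their limits as $\eps\to0$ by $O(\eps/\rho)$.
\item $|\Rm|\lesssim1+\eps\rho^{-3}$, $|H_\eps|\lesssim1$ and $|\nabla H_\eps|\lesssim\eps\rho^{-2}$.
\item $\|u\|_1\asymp\|\nabla u\|+\|u\|$ for invariant $u$. Moreover $\|\rho^{-1}\|\lesssim1$, the form $\rho^2b$ is regular, and $\|\rho^{-2}\|\asymp\|Z\|\asymp\eps^{-1/2}$.
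\item There is an invariant tensor $P$, smooth in $\eps$, whose symmetric part is $\eps\partial_\eps g_\eps$, whose skew part is a primitive of $\eps\partial_\eps H_\eps$, and such that $P=2e^2+O(\eps\rho^{-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $x\geq\eps$, the connection coefficients of the orthonormal frame are $\rho^{-1}$ times smooth functions of $(x,\eps,\eps/\rho)$. This class of functions is preserved by $\rho\partial_x$ and $\eps\partial_\eps$. For bounded $X$, by \eqref{eq:smooth}, a rescaled regular family is a family of smooth tensors on a fixed ball which is smooth down to $\eps=0$. The volume measure is a multiple of $y\,dx$. This proves i) and ii).

By \eqref{eq:Uy}, $g_\eps$ differs from $\eps^2g_{TN}$ by $O(\eps+\rho^2)$, with the corresponding bounds on derivatives. This gives the curvature bound in iii). Also $|H_\eps|^2=24U$, and $|\nabla H_\eps|\asymp\lambda|\nabla K|\lesssim|U'|+\kappa U/y$.

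For iv), note that $y/\rho^2\lesssim1$ and $yU\asymp x^2$. Apply Hardy's inequality $\int f^2dx\leq4\int x^2f'^2dx$ to a cut-off of $|u|$. The other claims follow from \eqref{eq:b} and \eqref{eq:Uy}.

Finally, $\eps\partial_\eps g_\eps=2e^2+O(\eps/\rho)$ by \eqref{eq:Uy}. The form $\eps\partial_\eps H_\eps$ is $O(\eps x)\,dx\wedge\omega$. Subtract $kH_\eps$, with the constant $k=O(\eps)$ chosen so that the coefficient has integral zero. The difference has a smooth invariant primitive $O(\eps x^2)\,\omega$. Adding $kb$ proves v).
\end{proof}

\section{The linearized flow}

\subsection{Gauge fixing}

For an invariant $u=h+\beta$, put $g=g_\eps+h$ and $H=H_\eps+d\beta$. We use DeTurck's gauge with a torsion correction:
$$
W^k=g^{ij}\big(\Gamma(g)-\Gamma(g_\eps)\big)^k_{ij}-\tfrac12\beta_{ij}H_\eps^{kij},\qquad \alpha_k=g^{ij}\nabla_i\beta_{jk}.
$$
By Proposition \ref{prop:soliton}, the gauge-fixed velocity has an expansion
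\begin{equation}\label{eq:velocity}
\big(-2E(g,H)+L_Wg\big)+\big(-d^*_gH+\iota_WH+d\alpha\big)=-2\Lambda Z+\cL u+N(u),
\end{equation}
with $\cL$ linear and $N$ at least quadratic. Its second-order part is $g^{ij}\nabla_i\nabla_ju$. For $|u|\leq\frac12$, Lemma \ref{lem:geometry} gives
$$
N(u)=\nabla_i\big((g^{ij}-g_\eps^{ij})\nabla_ju\big)+O\big(|\nabla u|^2+|u|^2\rho^{-2}\big).
$$
Hence, for any tensor $A$,
\begin{equation}\label{eq:N}
|(N(u),A)|\lesssim\big(|A|+\rho|\nabla A|,\ |\nabla u|^2+|u|^2\rho^{-2}\big)\leq[A]\,\|u\|_1^2 .
\end{equation}

The linear part of $W$ is $W_0(u)_k=\nabla_ih_{ik}-\frac12\nabla_k\tr h-\frac12\beta_{ij}H_{kij}$. Here and in the next two formulae $H$ is the background three-form. Differentiating \eqref{eq:velocity}, we obtain
\begin{equation}\label{eq:L}
\begin{split}
(\cL u)_{ij}={}&(\Delta_Lu)_{ij}+H_{ikl}\nabla_ku_{lj}-H_{jkl}\nabla_ku_{il}\\
&-H_{ikl}H_{jml}h_{km}-\tfrac12H_{lij}H_{lpq}\beta_{pq}+(\nabla H*u)_{ij},
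\end{split}
\end{equation}
where $\Delta_L$ is the Lichnerowicz Laplacian, equal to $-(dd^*+d^*d)$ on forms. Since $\Delta_Lg_\eps=0$ and $\Delta_Lb=-2\Lambda b$, it follows that
\begin{equation}\label{eq:LZ}
|(\cL u,Z)|\lesssim\eps^{-1/2}\|u\|_1 .
\end{equation}

We now identify the kernels of the two limits of $\cL$. Let $Y$ be the tensor, defined away from the poles, with components
$$
h_0=1,\qquad h_2=\cos(2x+\eps),\qquad \beta_2=\sin(2x+\eps),\qquad h_1=\beta_1=0 .
$$
We use the same letter for its limit on $S^3\times\RR$. Note that $|Y|^2=3$. In the next lemma, $\rho$ denotes $\min(x,\pi-x)$ on $S^3$ and $1+X$ on Taub--NUT space.

\begin{lemma}\label{lem:models}
Consider invariant tensors with $\nabla u$ and $u/\rho$ square integrable.
\begin{enumerate}[i)]
\item On $S^3\times\RR$, integrating over $S^3$, the quadratic form of $-\cL$ is non-negative. Its null space is spanned by $Y$ and $e^2$.
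\item On Taub--NUT space, the quadratic form of $-\Delta_L$ is non-negative. Its null space is spanned by $\omega_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The hypothesis on $u/\rho$ justifies the integrations by parts below.

Part i) is the linear stability of a Bismut-flat space \cite{Lee}. Set
$$
\bar\nabla_ku_{ij}=\nabla_ku_{ij}+\tfrac12H_{ikl}u_{lj}-\tfrac12H_{jkl}u_{il}.
$$
Inserting $H=2dV_{S^3}$ and the round curvature in \eqref{eq:L} gives $\cL=-\bar\nabla^*\bar\nabla$. The two Bismut connections of $S^3$ are flat. A $\bar\nabla$-parallel, rotationally invariant tensor is therefore determined by a rotationally invariant value at $x=0$, that is, by a combination of $g_{S^3}$ and $e^2$. Radial parallel transport turns these into $Y$ and $e^2$.

For ii), orient Taub--NUT space so that its parallel two-forms are self-dual. Composition with the identity and the three complex structures identifies two-tensors with four copies of $\Lambda^0\oplus\Lambda^2_-$. This identification is parallel and $K$-invariant, and turns $\Delta_L$ into the Hodge Laplacian. So the quadratic form is non-negative, and a null vector corresponds to four closed $K$-invariant anti-self-dual forms $\xi$ with $\xi/\rho\in L^2$.

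Write $\iota_K\xi=-df$. Then $\xi=df\wedge\theta+V*_{\RR^3}df$, and $d\xi=0$ says that $Vf$ is harmonic on $\RR^3\setminus\{0\}$. As $f$ is bounded near the origin, $Vf$ is a multiple of $1/X$ plus an entire harmonic function. Expanding in spherical harmonics, the condition $\xi/\rho\in L^2$ forces the entire function to be constant. Thus $\xi$ is a multiple of $\omega_0$. Since $SU(2)$ rotates the complex structures, only $\omega_0$ itself is an invariant null vector.
\end{proof}

\subsection{The slow modes}

For an invariant function $\zeta$, define
$$
T_\zeta=\nabla^2\zeta-\tfrac12(\Delta\zeta)g_\eps-4U\zeta\,e^2+\Lambda\zeta b-\tfrac12\iota_{\nabla\zeta}H_\eps,\qquad \cS\zeta=\Delta\zeta+(2\Lambda+8U)\zeta .
$$

\begin{lemma}\label{lem:conservation}
We have $(Z,T_\zeta)=0$, and for every invariant $u$,
\begin{equation}\label{eq:conservation}
\big((\cL+2\Lambda)u,T_\zeta\big)=-\big(W_0(u),\nabla\cS\zeta\big).
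\end{equation}
\end{lemma}

\begin{proof}
At $(g_\eps,H_\eps)$ we have $\lambda^2c^2=4U$, and integration by parts shows that $(u,T_\zeta)=\lambda I_\zeta(h,d\beta)/\Vol(g_\eps)$. So $(Z,T_\zeta)=0$ by Lemma \ref{lem:identity}.

By the same lemma, $I_\zeta$ annihilates $(-2E+2\Lambda g,-dd^*H+2\Lambda H)$ for every invariant pair near $(g_\eps,H_\eps)$. This variation vanishes at $(g_\eps,H_\eps)$, so $I_\zeta$ annihilates its linearization there. Only the gauge terms therefore contribute to the left side of \eqref{eq:conservation}.

The field $W_0$ is radial, so $L_{W_0}H_\eps=(\dv W_0)H_\eps$ and $(L_{W_0}g_\eps)(K,K)=W_0(c^2)$. Moreover $\Ric(\nabla\zeta)=(\Lambda+2U)\nabla\zeta$. The gauge terms thus contribute
$$
-\big(W_0,\nabla\Delta\zeta+(2\Lambda+4U)\nabla\zeta\big)+\big(\dv W_0,4U\zeta\big)-\big(W_0,4\zeta\nabla U\big),
$$
which is the right side of \eqref{eq:conservation}.
\end{proof}

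We apply this to two functions. Let $\varphi$ be a fixed smooth function of $\min(x,\bar x)$, equal to its argument on $[0,\frac12]$ and constant on $[1,\infty)$. Put
$$
\zeta_0=\cos(2x+\eps)=-2y-\cos L,\qquad \zeta_1=1+4\eps\varphi .
$$
By \eqref{eq:ODE} we have $\Delta y=2-2\Lambda y+4U\zeta_0$. By \eqref{eq:Uy}, the functions $\Delta x-2/\rho$ and $(U-1)/\eps+1/\rho$ are regular. Hence
\begin{equation}\label{eq:S}
\cS\zeta_0\ \text{ is constant},\qquad \cS\zeta_1=8+\eps\psi\quad\text{with }\psi\text{ regular}.
\end{equation}

Write $T_i=T_{\zeta_i}$ and $\Theta_i(u)=(u,T_i)$. The tensors $T_i-\Lambda\zeta_ib$ are regular, and evaluating them at $\eps=0$ gives
\begin{equation}\label{eq:T}
T_0=2(Y+e^2)+O(\eps\rho^{-2}),\qquad T_1=-4e^2+O(\eps\rho^{-2}).
\end{equation}
The errors tend to zero in $L^2$. We also have $|T_i|+\rho|\nabla T_i|\lesssim1+\eps\rho^{-2}$, and $\Theta_i$ and $\eps\partial_\eps\Theta_i$ are uniformly bounded on $L^2$.

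Let $\chi\geq0$ be a cut-off function, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Define
$$
\Xi(u)=\frac{(u,\chi(\rho/\eps)b)}{(b,\chi(\rho/\eps)b)},\qquad Y_\eps=\big(1-\chi(\rho/2\eps)\big)(q_0Y+q_1e^2).
$$
The constants $q_i$ are fixed by $\Theta_0(Y_\eps)=0$ and $\Theta_1(Y_\eps)=1$. By \eqref{eq:T} this is possible, with $(q_0,q_1)\to(\frac1{12},-\frac14)$ and $|\eps\partial_\eps q_i|\lesssim1$. Thus $[Y_\eps]+\|Y_\eps\|_1+\|\eps\partial_\eps Y_\eps\|\lesssim1$.

We have $\Xi(Z)=1$ and $\Xi(Y_\eps)=0$. The functional $\Xi$ is the pairing with $\eps^{-1}$ times a regular tensor supported in $\rho\leq3\eps$, up to a bounded factor. Both $\Xi$ and $\eps\partial_\eps\Xi$ have norm $O(\eps^{1/2})$ on $L^2$.

\begin{proposition}\label{prop:slow}
For every invariant $u$,
$$
\Theta_0\big((\cL+2\Lambda)u\big)=0,\qquad \big|\Theta_1\big((\cL+2\Lambda)u\big)\big|\lesssim\eps\|u\|_1 .
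$$
Furthermore,
$$
\Theta_1\big((\cL+2\Lambda)Y_\eps\big)=-2\Lambda+o(\eps),\qquad \|\rho\,\cL Y_\eps\|\lesssim\eps^{1/2}.
$$
\end{proposition}

\begin{proof}
The first line follows from \eqref{eq:conservation} and \eqref{eq:S}, because $|\nabla\psi|\lesssim\rho^{-1}$.

The tensor $\rho^2\cL Y_\eps$ is a bounded combination of two regular tensors. Their limits vanish by Lemma \ref{lem:models}. Hence $|\cL Y_\eps|\lesssim\eps\rho^{-3}$, which gives the last estimate.

It remains to find the limit of $(W_0(Y_\eps),\nabla\psi)$. Both factors are $O(\rho^{-1})$, so we may pass to the limit under the integral. We work on $S^3$, with the measure $\frac2\pi\sin^2x\,dx$. There $W_0(e^2)=0$ and $W_0(Y)=-\frac12\nabla f$, where $f=\tr Y=1+2\cos2x$ satisfies $\Delta f=-8f$. Up to a constant, $\psi$ tends to
$$
8U_1+4(\Delta+8)\varphi,\qquad U_1=\lim_{\eps\to0}(U-1)/\eps .
$$
The second term does not contribute, since $(\nabla f,\nabla(\Delta+8)\varphi)=8(f,(\Delta+8)\varphi)=0$.

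By \eqref{eq:ODE}, $(\sin^2x\,U_1')'=-\frac4\pi\sin^2x$, and $U_1'(\frac\pi2)=0$ by symmetry. So $\sin^2x\,U_1'$ equals $1$ at $x=0$ and $-1$ at $x=\pi$. As $f$ has mean zero,
$$
(\nabla f,\nabla U_1)=\frac2\pi\Big[f\sin^2x\,U_1'\Big]_0^\pi=-\frac{12}\pi .
$$
The required limit is $\frac1{12}\cdot(-\frac12)\cdot8\cdot(-\frac{12}\pi)=\frac4\pi$. Now \eqref{eq:conservation} gives $-4\eps/\pi+o(\eps)$, as claimed.
\end{proof}

All other modes decay at a uniform rate.

\begin{proposition}\label{prop:gap}
There is $c_0>0$ such that, for small $\eps$, every invariant $w$ with $\Theta_0(w)=\Theta_1(w)=\Xi(w)=0$ satisfies $-(\cL w,w)\geq c_0\|w\|_1^2$.
\end{proposition}

\begin{proof}
Suppose not. Then there are $\eps_j\to0$ and tensors $w_j$ satisfying the constraints, with $\|w_j\|_1=1$ and $\liminf(\cL w_j,w_j)\geq0$. Write $-(\cL w,w)=\|\nabla w\|^2+B(w)$. By Lemma \ref{lem:geometry}, the integrand of $B$ is
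$$
O\big((1+\eps\rho^{-3})|w|^2+|w||\nabla w|\big).
$$
So the region $R\eps_j\leq\rho\leq R^{-1}$ contributes $O(R^{-1})$ to $B(w_j)$.

Pass to a subsequence. The components of $w_j$ converge weakly in $H^1_{loc}$ to those of a tensor $w_S$ on $S^3\times\RR$. In the coordinate $X$, the components of $\eps_j^{1/2}w_j$ converge weakly to those of a tensor $w_{TN}$ on Taub--NUT space. Both limits satisfy the hypotheses of Lemma \ref{lem:models}.

By Rellich's theorem and the estimate on the intermediate region, $B(w_j)$ converges to the sum of the contributions of the two limits. The gradient term is lower semicontinuous. Hence a positive combination of the two quadratic forms of Lemma \ref{lem:models}, evaluated on $w_S$ and $w_{TN}$, is at most zero. Thus $w_S$ is a combination of $Y$ and $e^2$, and $w_{TN}$ is a multiple of $\omega_0$.

Since $\|w_j/\rho\|\leq1$, no $L^2$ mass of $w_j$ concentrates at the poles. By \eqref{eq:T}, the constraints $\Theta_i(w_j)=0$ then give $w_S=0$. The constraint $\Xi(w_j)=0$ gives $w_{TN}=0$. Consequently $B(w_j)\to0$ and $\|w_j\|\to0$, and then $\|\nabla w_j\|\to0$. This contradicts Lemma \ref{lem:geometry} iv).
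\end{proof}

\section{Finite-time collapse}

\subsection{Modulation}

We add to \eqref{eq:reduced} the Lie derivative of each unknown along $r^{-2}W$, which changes solutions only by diffeomorphisms. We look for a solution of the form
$$
g=r^2(g_\eps+h),\qquad H=r^2(H_\eps+d\beta),
$$
where $r$ and $\eps$ depend on time. Introduce the time $\sigma$ by $d\sigma=r^{-2}dt$, and denote $\partial_\sigma$ by a dot. Define $m$ and $\ell$ by
\begin{equation}\label{eq:parameters}
(\log r^2)^{\textstyle\cdot}=-2\Lambda+m,\qquad (\log\eps)^{\textstyle\cdot}=\ell .
\end{equation}
By \eqref{eq:velocity}, the equations for $g$ and $H$ hold provided that $u=h+\beta$ solves
\begin{equation}\label{eq:u}
\dot u=(\cL+2\Lambda)u+N(u)+F-m(Z+u)-\ell P .
\end{equation}
Here $F=z^{-2}(dz^2+\eta^2-K^\flat\otimes K^\flat+\eta\wedge K^\flat)$, with $K^\flat=g(K,\cdot)$. The initial data are
$$
u=0,\qquad \eta=0,\qquad r=1,\qquad \eps=\eps_0,\qquad z=z_0/\Lambda(\eps_0),
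$$
where $\eps_0$ is small and $z_0\in[\frac13,3]$ is a constant. We determine $m$ and $\ell$ by requiring
\begin{equation}\label{eq:constraints}
\Xi(u)=\Theta_0(u)=0
\end{equation}
at all times.

Differentiating \eqref{eq:constraints} gives two linear equations for $m$ and $\ell$. They are uniquely solvable for small $\|u\|$, because $\Xi(Z)=1$, $\Theta_0(Z)=0$ and $\Theta_0(P)=4+o(1)$. After integration by parts, $m$ and $\ell$ are smooth functions of $(u,z,\eta)\in C^1\times C^1\times C^0$ and of $r,\eps$. They are thus terms of lower order in a quasilinear parabolic system with scalar principal symbol. The usual contraction argument in H\"older spaces gives a unique smooth local solution. It is invariant and depends continuously on $z_0$.

Put $\tau=r^2/\Lambda$, and let $p$ be as in Lemma \ref{lem:p}, for the metric $g$. Let $[0,\sigma_*)$ be the maximal interval on which the solution exists and satisfies
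\begin{equation}\label{eq:bootstrap}
\eps<2\eps_0,\quad \|u\|<\eps^{11/4},\quad [u]<\eps^{5/4},\quad |p|<\eps^{3/2}r,\quad \tfrac14\tau<z<4\tau .
\end{equation}
In what follows we work on this interval. All constants are independent of $\eps_0$ and $z_0$, and $\eps_0$ is sufficiently small.

Set $z_*=\min z$ and $\delta=\eps^2r^4/z_*^2$. By \eqref{eq:bootstrap} we have $\delta\asymp\eps^4$ and
\begin{equation}\label{eq:F}
z/z_*=1+O(\eps^{5/2}),\qquad F=-\delta\,Ue^2+O(\eps^{9/2}).
\end{equation}

\begin{lemma}\label{lem:modulation}
We have
\begin{equation}\label{eq:ell}
\ell=-\big(\tfrac12+o(1)\big)\delta+O\big(\eps^{-1}\|u\|_1^2\big).
\end{equation}
Moreover $|\ell|\lesssim\eps^{5/2}$ and $|m|\lesssim\eps^{-3/2}\|u\|+\eps^{5/2}\lesssim\eps^{5/4}$.
\end{lemma}

\begin{proof}
Differentiate $\Theta_0(u)=0$. By Lemma \ref{lem:conservation} and Proposition \ref{prop:slow},
$$
\ell\big(\Theta_0(P)+O(\|u\|)\big)=\Theta_0(F)+\Theta_0(N(u)).
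$$
By \eqref{eq:T} and \eqref{eq:F}, $\Theta_0(F)=-(2+o(1))\delta$. Since $[T_0]\lesssim\eps^{-1}$, formula \eqref{eq:ell} follows from \eqref{eq:N}. The first inequality in \eqref{eq:N} also bounds $|\Theta_0(N(u))|$ by a multiple of $[u]^2(1+\eps\rho^{-2},\rho^{-2})\lesssim[u]^2$. Hence $|\ell|\lesssim\eps^{5/2}$.

Next differentiate $\Xi(u)=0$. Moving both derivatives onto the test tensor gives $|\Xi(\cL u)|\lesssim\eps^{-3/2}\|u\|$. By \eqref{eq:N}, $|\Xi(N(u))|\lesssim[u]^2$. The remaining terms are $O(\eps^4+|\ell|)$.
\end{proof}

\subsection{A priori estimates}

Decompose
$$
u=vY_\eps+w,\qquad v=\Theta_1(u).
$$
Then $w$ satisfies the constraints of Proposition \ref{prop:gap}. We have $|v|+\|w\|\asymp\|u\|$ and $\|u\|_1\lesssim|v|+\|w\|_1$.

Let $\Pi w=w-\nu Z$ be the $L^2$ projection of $w$ orthogonal to $Z$. Since $\|Z\|^2\asymp\eps^{-1}$ and $\|\rho Z\|\lesssim1$,
\begin{equation}\label{eq:nu}
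|\nu|\lesssim\eps\|w\|_1,\qquad |\nu|\lesssim\eps^{1/2}\|w\| .
\end{equation}
As $[Z]\lesssim\eps^{-2}$, the second bound and \eqref{eq:bootstrap} give $[\Pi w]\lesssim\eps^{5/4}$. Also $\nu=-\Xi(\Pi w)$, so that $\|\Pi w\|\asymp\|w\|$.

\begin{proposition}\label{prop:energy}
We have $\|u\|\lesssim\eps^3$ and
\begin{equation}\label{eq:drift}
\eps(\sigma)^{-3}=\eps_0^{-3}+\frac32\int_0^\sigma\eps^{-3}\delta\,d\sigma+O\Big(\int_0^\sigma o(\eps)\,d\sigma\Big).
\end{equation}
In particular $\eps^{-3}-\eps_0^{-3}\asymp\int_0^\sigma\eps\,d\sigma$, and so $\eps\leq\eps_0$.
\end{proposition}

\begin{proof}
Differentiate $v=\Theta_1(u)$ and use \eqref{eq:u}. Proposition \ref{prop:slow}, Lemma \ref{lem:modulation} and \eqref{eq:N} give
\begin{equation}\label{eq:v}
\dot v=-(2\Lambda+o(\eps))v+O\big(\eps\|w\|_1+\eps^4+\eps^{-1}\|u\|_1^2\big).
\end{equation}
Since $|v|\lesssim\eps^{11/4}$, Young's inequality yields a constant $C_1$ with
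\begin{equation}\label{eq:v2}
(v^2)^{\textstyle\cdot}\leq-\eps v^2+C_1\big(\eps\|w\|_1^2+\eps^7\big).
\end{equation}

Next, the $L^2$ product and the unit vector $Z/\|Z\|$ have bounded derivatives under $\eps\partial_\eps$. So $(\|\Pi w\|^2)^{\textstyle\cdot}=2(\dot w,\Pi w)+O(|\ell|\|w\|^2)$, where
$$
\dot w=\cL w+v\cL Y_\eps+N(u)-mZ+G,
$$
$$
G=(2\Lambda-m)u+F-\ell P-\dot vY_\eps-v\ell\,\eps\partial_\eps Y_\eps .
$$
The term $mZ$ is orthogonal to $\Pi w$. By Propositions \ref{prop:slow} and \ref{prop:gap}, together with \eqref{eq:N}, \eqref{eq:LZ} and \eqref{eq:nu},
\begin{align*}
(\cL w,\Pi w)&\leq-\big(c_0-O(\eps^{1/2})\big)\|w\|_1^2,\\
|(v\cL Y_\eps,\Pi w)|&\lesssim\eps^{1/2}|v|\,\|w\|_1,\\
|(N(u),\Pi w)|&\lesssim\eps^{5/4}\|u\|_1^2 .
\end{align*}
By \eqref{eq:ell} and \eqref{eq:v}, $\|G\|\lesssim\eps|v|+\eps\|w\|_1+\eps^4+\eps^{-1}\|u\|_1^2$. Using $\|w\|\lesssim\eps^{11/4}$, we obtain
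\begin{equation}\label{eq:w2}
(\|\Pi w\|^2)^{\textstyle\cdot}\leq-c_0\|w\|_1^2+C_2\big(\eps v^2+\eps^8\big).
\end{equation}

Put $\cE=\|\Pi w\|^2+(C_2+1)v^2$, so that $\cE\asymp\|u\|^2$. From \eqref{eq:v2} and \eqref{eq:w2},
$$
\dot\cE\leq-\tfrac12c_0\|w\|_1^2-\eps v^2+O(\eps^7).
$$
Because $\ell=o(\eps)$, there is $c_1>0$ such that, for $j=4$ and $j=6$,
$$
(\eps^{-j}\cE)^{\textstyle\cdot}\leq-c_1\eps^{-j}\big(\|w\|_1^2+\eps\cE\big)+O(\eps^{7-j}).
$$
We have $\cE(0)=0$. The case $j=6$ shows that $\eps^{-6}\cE$ is bounded, which is the first claim. The case $j=4$ gives
$$
\int_0^\sigma\eps^{-4}\|w\|_1^2\,d\sigma\lesssim\int_0^\sigma\eps^3\,d\sigma .
$$
Also $\eps^{-4}v^2\lesssim\eps^2$. Integrating $(\eps^{-3})^{\textstyle\cdot}=-3\eps^{-3}\ell$ and using \eqref{eq:ell} proves \eqref{eq:drift}.
\end{proof}

\begin{lemma}\label{lem:pointwise}
We have $[u]\lesssim\eps^{3/2}$ and $|p|\lesssim\eps^2r$. For each $j\geq1$,
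\begin{equation}\label{eq:higher}
\rho^j\big(|\nabla^ju|+|\nabla^j\log z|+|\nabla^{j-1}(\eta/z)|\big)=o(1).
\end{equation}
\end{lemma}

\begin{proof}
Work on one of the regions of Lemma \ref{lem:geometry} i), and rescale space and time parabolically by $\rho_0$. Over a unit time interval, $\eps$ changes by a factor $1+o(1)$. The tensors $Z$ and $P$ are $O(\rho^{-2})$. By \eqref{eq:bootstrap}, equation \eqref{eq:u} therefore takes the form
$$
\dot u=A^{ij}\nabla_i\nabla_ju+O(|u|+|\nabla u|)+O(|m|+|\ell|+\eps^4),
$$
with $A$ uniformly close to the inverse of a metric of bounded geometry. By Lemma \ref{lem:modulation} and Proposition \ref{prop:energy}, the last term is $O(\eps^{3/2})$. Since $|u|$ is invariant, its root mean square on the region is $O(\rho_0^{-3/2}\|u\|)=O(\eps^{3/2})$. The interior parabolic $L^q$ estimates \cite[Chapter VII]{Lie}, with $q$ large, give $[u]\lesssim\eps^{3/2}$. They apply down to $\sigma=0$, where $u=0$.

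For $p$ we use Lemma \ref{lem:p}, to which the gauge only adds a transport term. The function $D$ of $(g_\eps,H_\eps)$ is at least $Uy'^2/2y^2+2U\gtrsim\rho^{-2}$. By \eqref{eq:bootstrap}, the evolving pair thus satisfies
$$
D\gtrsim(r\rho)^{-2},\qquad \frac{|\lambda|c^3}{a^2}+\frac{2c|c_s|}z\lesssim\frac{\eps^2}{r\rho^2},\qquad \frac{|p|^2}{z^2}\lesssim\frac{\eps^5}{r^2}.
$$
Moreover $\partial_t\log(\eps^2r)=O(\eps r^{-2})$, and $p$ vanishes at $t=0$ and at the poles. For a large constant $C$, the maximum principle shows that $|p|$ cannot reach $C\eps^2r$.

Finally, in a rescaled region, write $\eta=z_1d\phi$, where $z_1$ is the value of $z$ at one point. Then $\log z$ and $\phi$ have gradients of size $o(1)$. They satisfy scalar heat equations whose right sides are uniformly smooth functions of the unknowns and their first derivatives, or radial primitives of such functions. Differentiating these equations and \eqref{eq:u} in space, and repeating the $L^q$ estimates, bounds all spatial derivatives. Interpolation gives \eqref{eq:higher}.
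\end{proof}

We have improved the first four conditions in \eqref{eq:bootstrap}. The last one says that the base and the fibre become singular at the same time, and it is arranged by the choice of $z_0$.

\begin{proposition}\label{prop:shooting}
There is $z_0\in[\frac13,3]$ for which $\sigma_*=\infty$.
\end{proposition}

\begin{proof}
By \eqref{eq:parameters}, Lemma \ref{lem:modulation} and the maximum principle for the third equation in \eqref{eq:reduced},
\begin{equation}\label{eq:rates}
\frac{d\tau}{dt}=-2+o(1),\qquad \frac d{dt}\min z\geq-2,\qquad \frac d{dt}\max z\leq-2+o(1).
\end{equation}
Let $A_+$ be the set of $z_0$ for which $\min z>2\tau$ at some $\sigma<\sigma_*$. Let $A_-$ be the set of those for which $\max z<\frac12\tau$ at some $\sigma<\sigma_*$. Both are open, by continuous dependence. By \eqref{eq:rates}, either inequality persists once it holds, so the two sets are disjoint. They contain $3$ and $\frac13$ respectively. By connectedness, some $z_0$ lies in neither.

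For this $z_0$, \eqref{eq:F} gives $\frac13\tau\leq z\leq3\tau$ on $[0,\sigma_*)$. Suppose that $\sigma_*<\infty$. Then $r$ and $\eps$ stay bounded away from zero, and by Lemma \ref{lem:pointwise} the solution extends smoothly to $\sigma_*$. All the inequalities in \eqref{eq:bootstrap} are strict there, by Proposition \ref{prop:energy} and Lemma \ref{lem:pointwise}. This contradicts maximality.
\end{proof}

\subsection{Main result}

We can now give the precise form of Theorem \ref{th:intro}. A point of $M\cong S^2\times S^4$ is called \emph{equatorial} or \emph{polar} according to its position in the fibre.

\begin{theorem}\label{th:main}
There is a smooth solution $(\bar g,\bar H)$ of \eqref{eq:GRF} on $M\times[0,T)$, with $T<\infty$, and there are functions
$$
\eps(t)\sim\Big(\frac{2\pi}{3|\log(T-t)|}\Big)^{1/3},\qquad r(t)^2\sim\frac4\pi\,\eps(t)(T-t),
$$
such that the following hold as $t\to T$.
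\begin{enumerate}[i)]
\item There are constants $c_*,C>0$ such that every ball $B$ of radius $c_*r$ centred at an equatorial point satisfies
$$
|\Rm|+|\bar H|^2\leq(c_*r)^{-2}\ \text{ on }B,\qquad \Vol B\leq C\eps r^6 .
$$
In particular, the solution is locally collapsing at $T$.
\item Based at a polar point, $(\eps r)^{-2}(\bar g,\bar H)$ converges in the smooth Cheeger--Gromov sense to $(g_{TN}+g_{\RR^2},0)$.
\item $\sup_M|\Rm|\asymp|\log(T-t)|/(T-t)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the solution given by Proposition \ref{prop:shooting}, undo the gauge, and apply Proposition \ref{prop:reduction}. The diffeomorphisms involved preserve the equator and the poles.

By Proposition \ref{prop:energy}, if $\int_0^\infty\eps\,d\sigma$ were finite then $\eps$ would be bounded below, which is absurd. So the integral diverges and $\eps\to0$. Since $(\log\tau)^{\textstyle\cdot}=-2\Lambda+o(\eps)$, we also have $\tau\to0$. By \eqref{eq:rates}, the time $t$ tends to a finite limit $T$ as $\sigma\to\infty$, and $\tau\sim2(T-t)$.

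As $z\leq3\tau\to0$, \eqref{eq:rates} and \eqref{eq:F} give $z\sim2(T-t)$ uniformly. Therefore
$$
\eps^{-3}\delta\,d\sigma=\frac\Lambda\eps\,\frac\tau{z_*^2}\,dt=\frac{1+o(1)}{\pi(T-t)}\,dt .
$$
The formula for $\eps$ follows from \eqref{eq:drift}, and the one for $r$ from $r^2=\Lambda\tau$.

Consider now $r^{-2}\bar g$. Its fibres are $(S^4,g_\eps+h)$. Its base has squared radius $z/r^2\asymp\eps^{-1}$, so the curvature $\omega'$ of the connection has norm $O(\eps)$. By Lemma \ref{lem:pointwise}, on each region of Lemma \ref{lem:geometry} i) the pair $(\rho_0r)^{-2}(\bar g,\bar H)$ is locally $o(1)$-close, in every $C^j$ norm, to the product of $\rho_0^{-2}(g_\eps,H_\eps)$ with a flat plane. Taking $\rho_0\asymp\eps$ proves ii). In general we obtain
$$
|\Rm|+|\bar H|^2\lesssim(r\rho)^{-2}.
$$
Taub--NUT space is not flat, so $\sup_M|\Rm|\asymp(\eps r)^{-2}$, which is iii).

Near the equator $\rho\asymp1$, and this gives the curvature bound in i) for small $c_*$. The ball $B$ projects into a disc of area $O(r^2)$ for the metric $z_*\gamma'$, and each fibre has volume $O(\eps r^4)$. This gives the volume bound.
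\end{proof}

\begin{proof}[Proof of Theorem \ref{th:intro}]
The form $\bar H$ is exact because $H^3(S^2\times S^4,\RR)=0$. For $n>6$, take the product of the solution in Theorem \ref{th:main} with a static flat torus.
\end{proof}

\begin{remark}
The drift \eqref{eq:ell} is caused by the term $-z^{-2}K^\flat\otimes K^\flat$, that is, by the curvature of the bundle over $S^2$. On $S^4$ alone, Proposition \ref{prop:soliton} gives solitons which are arbitrarily collapsed at the scale of their curvature near the equator, but each of them keeps its value of $\eps$ until it becomes extinct. We do not know whether a single solution on a closed four-manifold can collapse in finite time.
\end{remark}

\end{document}
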